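\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{question}{Question}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\cov}{\mathrm{cov}}
\newcommand{\tail}{\mathrm{tail}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}

\title{Space Complexity of Exact Weighted Minimum Cut\\ in Multi-Pass Streams}
\author{Claude}
\date{Autonomous unpublished manuscript}

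\begin{document}
\maketitle

\begin{abstract}
We study the problem of computing an exact global minimum cut of a weighted $n$-vertex graph from a stream. One pass is known to require $\Omega(n^2)$ bits. With $\Ot(n)$ bits, two passes suffice for simple unweighted graphs, but the best algorithm for weighted graphs, due to Mukhopadhyay and Nanongkai (STOC 2020), makes $O(\log n)$ passes. We show that three passes are necessary and sufficient.

More precisely, we give a three-pass algorithm that uses $\Ot(n)$ bits and a two-pass algorithm that uses $\Ot(n^{3/2})$ bits, and we prove that every randomized two-pass algorithm needs $\Omega(n^{3/2})$ bits. For polynomially bounded integer weights, this determines the space complexity for every constant number of passes, up to polylogarithmic factors: it is $n^2$ for one pass, $n^{3/2}$ for two, and $n$ for three or more. Both algorithms find all minimum cuts. They are deterministic on insertion-only streams and extend, with randomization, to general turnstile streams.
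\end{abstract}

\section{Introduction}

A graph streaming algorithm reads the edges of its input in sequence, possibly several times, using much less memory than the graph would occupy (see the survey \cite{McG14}). Its main costs are its space and its number of passes. We ask how these costs trade off for the global minimum cut problem, in which the vertices must be split into two nonempty sets so that the total weight between them is as small as possible. Of particular interest is the \emph{semi-streaming} regime of $\Ot(n)$ bits, where $n$ is the number of vertices and $\Ot(\cdot)$ hides factors polylogarithmic in $n$.

\subsection{Single-Pass Streams}

The single-pass case is now well understood. Ding, Garces, Li, Lin, Nelson, Shah and Woodruff \cite{DGL25} showed that a $(1+\eps)$-approximation in insertion-only streams takes $\widetilde{\Theta}(n/\eps)$ bits for $\eps>1/n$. Liu, Nguyen, Shah and Woodruff \cite{LNSW26} extended the upper bound to streams in which weights may also decrease. An exact answer requires $\Omega(n^2)$ bits, even for simple unweighted graphs \cite{Zel11}. For such graphs, this barrier disappears if the edges arrive in random order \cite{DGL25}. If the order is adversarial, an exact algorithm with subquadratic space has to read its input again.

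\subsection{Multi-Pass Streams}

For simple unweighted graphs, a second pass brings the space down to $\Ot(n)$ \cite{RSW18,ACK19,AD21}. The reason is that only $O(n)$ edges of such a graph lie in near-minimum cuts with at least two vertices on each side \cite{RSW18}. One pass can locate these cuts, and the next can store their edges. The random-order algorithm of \cite{DGL25} rests on the same fact.

This fact fails for weighted graphs. Consider a cycle of very heavy edges together with a complete graph of light edges. All $\binom n2$ cuts that split the cycle into two arcs are nearly minimum, and every edge lies in one of them. Their exact values determine the whole graph, so we cannot afford to compute them all.

Mukhopadhyay and Nanongkai \cite{MN20} search these values adaptively. They reduce the problem to finding minima of Monge matrices by divide and conquer, which gives a semi-streaming algorithm with $O(\log n)$ passes. Kenneth-Mordoch and Krauthgamer \cite{KK25} gave a smooth tradeoff, with $O(r)$ passes and $\Ot(n^{1+O(1/r)})$ space. To our knowledge, no semi-streaming algorithm with a constant number of passes was known, and nothing ruled out one with two passes. The polynomial pass lower bound of Assadi, Chen and Khanna \cite{ACK19} concerns minimum $s$--$t$ cuts and does not apply to global ones.

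\begin{question}\label{q:passes}
How many passes does a semi-streaming algorithm need to compute an exact minimum cut of a weighted graph?
\end{question}

\begin{question}\label{q:space}
How much space is needed with fewer passes? In particular, are weighted graphs harder than simple graphs?
\end{question}

We answer both questions with matching upper and lower bounds, stated in Section~\ref{sec:results}.

\section{Preliminaries}

\subsection{Streams and Cut Sparsifiers}

The input is a graph $G$ on $V=[n]$, given by $\poly(n)$ updates. Each update adds an integer of magnitude at most $\poly(n)$ to the weight $w_G(uv)$ of one pair of vertices. In an \emph{insertion-only} stream all increments are positive. In a \emph{turnstile} stream they may have either sign, but the final weights are nonnegative. Space is the number of bits kept between consecutive updates, and high probability means probability $1-1/\poly(n)$.

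For disjoint $A,B\subseteq V$, let $w_G(A,B)$ be the total weight between $A$ and $B$. The value of a cut $\varnothing\ne S\subsetneq V$ is $w_G(S)=w_G(S,V\setminus S)$, and $\lambda$ is the minimum cut value. The \emph{slack} of $S$ is $w_G(S)-\lambda$. We write $R\le G$ if $R$ has integer weights with $0\le w_R(uv)\le w_G(uv)$ for all pairs $uv$.

Our algorithms need only constant accuracy, and from now on we fix $\eps=1/50$. We use a one-sided form of cut sparsification, which is obtained from the usual form by scaling.

\begin{definition}[Sparsifier]
A graph $H$ is a \emph{sparsifier} of $G$ if $(1-\eps)w_G(S)\le w_H(S)\le w_G(S)$ for every cut $S$.
\end{definition}

\begin{lemma}\label{lem:sparsifier}
A sparsifier with $\Ot(n)$ edges can be computed in one pass with $\Ot(n)$ bits
\begin{enumerate}
\item[(a)] deterministically in insertion-only streams (\cite{BSS12} with merge-and-reduce; see \cite{McG14});
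\item[(b)] with high probability in turnstile streams, by a linear sketch of the weights (\cite{CKL22}; see also \cite[Theorem~1.1]{LMW26}).
\end{enumerate}
\end{lemma}

Both of our algorithms compute a sparsifier of $G$ in their first pass. It reveals the connected components of $G$, so we assume throughout that $\lambda>0$.

\subsection{Tree Packing}

A cut \emph{$2$-respects} a spanning tree if at most two edges of the tree cross it. We use Karger's reduction to such cuts \cite{Kar00} in the following deterministic form.

\begin{lemma}\label{lem:trees}
From a sparsifier $H$ of $G$, one can compute in deterministic polynomial time a set $\cT$ of $O(\log n)$ spanning trees on $V$ such that every minimum cut of $G$ $2$-respects some tree in $\cT$.
\end{lemma}

\begin{proof}
Let $\lambda_H\ge(1-\eps)\lambda$ be the minimum cut value of $H$. Every minimum cut of $G$ has value at most $1.1\lambda_H$ in $H$. There are $O(n^2)$ cuts of value at most $1.1\lambda_H$ in $H$ \cite{Kar00}. They can be listed by assigning the vertices to sides one at a time and pruning with maximum flow computations. Let $\cU$ consist of those that $2$-respect none of the trees chosen so far.

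By the tree packing theorem of Nash-Williams \cite{NW61}, some distribution on spanning trees contains each pair $uv$ with probability at most $2w_H(uv)/\lambda_H$. Hence some tree crosses the cuts of $\cU$ at most $2.2|\cU|$ times in total. We find one as a minimum spanning tree, where the cost of a pair is the number of cuts of $\cU$ that separate it. Every cut is crossed at least once, so at most $0.6|\cU|$ cuts are crossed three or more times. After $O(\log n)$ such rounds, $\cU$ is empty.
\end{proof}

Deleting two distinct edges $e,f$ from a spanning tree $T$ leaves three components. Let $M(e,f)$ be the vertex set of the middle one, which touches both edges. Let $X(e,f)$ and $Y(e,f)$ be the vertex sets of the components that touch only $e$ and only $f$, respectively. The cut crossed by exactly the tree edges $e$ and $f$ is $M(e,f)$.

An edge $uv$ of $G$ \emph{covers} a tree edge $e$ if $e$ lies on the path from $u$ to $v$ in $T$. Thus $uv$ crosses $M(e,f)$ if and only if it covers exactly one of $e$ and $f$.

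\section{Overview of Results}\label{sec:results}

\begin{table}[ht]
\caption{Space Complexity of Exact Minimum Cut in Adversarial-Order Streams}
\label{tab:results}
\renewcommand{\arraystretch}{1.3}
\begin{center}
\begin{tabular}{|l|l|l|l|}
\hline
Graphs & Passes & Upper Bound & Lower Bound\\
\hline\hline
Simple or weighted & $1$ & $\Ot(n^2)$ (store the graph) & $\Omega(n^2)$ \cite{Zel11}\\
\hline
Simple & $2$ & $\Ot(n)$ \cite{RSW18,AD21} & $\Omega(n)$ \cite{HRR98}\\
\hline
Weighted & $O(\log n)$ & $\Ot(n)$ \cite{MN20} & $\Omega(n/\log n)$ \cite{HRR98}\\
\hline\hline
Weighted & $2$ & $\Ot(n^{3/2})$ (Theorem~\ref{thm:two}) & $\Omega(n^{3/2})$ (Theorem~\ref{thm:lower})\\
\hline
Weighted & $3$ & $\Ot(n)$ (Theorem~\ref{thm:three}) & $\Omega(n)$ \cite{HRR98}\\
\hline
\end{tabular}
\end{center}
\end{table}

Table~\ref{tab:results} compares our bounds with earlier ones. Our main result lowers the number of semi-streaming passes from $O(\log n)$ to three.

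\begin{theorem}\label{thm:three}
There is a three-pass streaming algorithm that computes a minimum cut of a weighted graph and its exact value using $\Ot(n)$ bits of space and polynomial time. All minimum cuts can be listed from its final memory state. The algorithm is deterministic on insertion-only streams and succeeds with high probability on turnstile streams.
\end{theorem}

The same method gives subquadratic space in two passes.

\begin{theorem}\label{thm:two}
There is a two-pass streaming algorithm that uses $\Ot(n^{3/2})$ bits of space and has all the other guarantees of Theorem~\ref{thm:three}.
\end{theorem}

Neither the number of passes in Theorem~\ref{thm:three} nor the exponent in Theorem~\ref{thm:two} can be improved.

\begin{theorem}\label{thm:lower}
Every randomized two-pass algorithm that outputs the minimum cut value of a weighted graph with probability at least $2/3$ needs $\Omega(n^{3/2})$ bits of space. The same holds for algorithms that output only the vertex partition of a minimum cut. Both bounds hold for insertion-only streams that list each edge once, with an integer weight of size $O(n^4)$.
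\end{theorem}

Deciding connectivity in $p$ passes takes $\Omega(n/p)$ bits \cite{HRR98}. Together with \cite{Zel11}, the three theorems therefore show that the $p$-pass space complexity of exact weighted minimum cut is
\[
\widetilde\Theta(n^2)\ \text{ for } p=1,\qquad
\widetilde\Theta(n^{3/2})\ \text{ for } p=2,\qquad
\widetilde\Theta(n)\ \text{ for } 3\le p\le \mathrm{polylog}(n).
\]
This holds for deterministic and randomized algorithms on insertion-only streams, and for randomized algorithms on turnstile streams. Replacing weights by parallel edges shows that Theorem~\ref{thm:lower} also applies to unweighted multigraphs. So the known two-pass semi-streaming algorithms cannot drop their assumption that the graph is simple.

\subsection{Our Techniques}

\paragraph{Ambiguous Cuts.}
As in \cite{RSW18,DGL25}, we first use rough estimates to shortlist cuts and then evaluate the shortlist. Estimating whole cut values can leave $\Theta(n^2)$ cuts on the list. We instead split each value into a part that we know exactly and a \emph{residual} that we know up to a factor $1-\eps$. A cut needs further attention only if its residual is positive and its slack is at most $\eps$ times its residual. We call such cuts \emph{ambiguous}. The last pass spends one counter on each of them, so the task is to choose residuals for which few cuts are ambiguous.

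\paragraph{Counting Ambiguous Cuts.}
We show that any large family of near-minimum cuts that $2$-respect a tree contains four cuts that cross like four diameters of a circle. They divide the vertices into eight sectors. Each sector is itself a cut, of value at least $\lambda$. This forces the weight between non-adjacent sectors to be at most the total slack of the four cuts. We choose residuals that are at most a constant times this weight. Four crossing cuts with comparable residuals then cannot all be ambiguous.

This argument draws on several earlier ideas. The circular structure of crossing cuts is due to Dinitz, Karzanov and Lomonosov \cite{DKL76} for minimum cuts and to Bencz\'ur \cite{Ben95} for near-minimum cuts. Lemma~\ref{lem:chains} is a variant of the observation on ``interesting'' tree edges in \cite{MN20}. The peeling in Lemma~\ref{lem:zigzag} adapts Perles' zigzag argument for chords of a convex polygon (see \cite{FJK20}, and \cite{CP92} for pairwise crossing chords). What is new is the choice of residuals and the resulting bounds on the number of ambiguous cuts.

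\paragraph{Three Passes.}
After one pass we know the trees. A centroid decomposition, also used for $2$-respecting cuts in \cite{GZ22}, assigns to each pair $e,f$ of tree edges a vertex $c$ between them. A graph edge whose tree path avoids $c$ cannot cover both $e$ and $f$. The contribution of such edges is therefore a function of $e$ plus a function of $f$, and the second pass counts it exactly. The residual comes from the edges that pass through $c$. With this choice, only $\Ot(n)$ cuts are ambiguous.

\paragraph{Two Passes.}
Now the residual must be chosen before the trees are known. Each vertex keeps a summary of its $O(k)$ heaviest edges, and the residual is the weight that these summaries miss. Little residual weight can be concentrated on any $k$ neighbors of a vertex. This gives the contradiction we need when three consecutive sectors contain at most $k$ vertices in total. We obtain $\Ot(nk+n^2/k)$ ambiguous cuts and take $k\approx\sqrt n$.

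\paragraph{Lower Bound.}
The stream begins with a $k\times k^2$ bit matrix, where $k=\Theta(\sqrt n)$, encoded in the chords of a heavy cycle. The rest of the stream selects one row and one column, and the minimum cut reveals the selected entry. Each selection is hidden in a table of $k^3$ symbols, in such a way that one pass with $o(k^3)$ bits learns almost nothing about it. When the matrix goes by for the second time, the algorithm still does not know which entry to remember.

\subsection{Open Problems}

We have not optimized the logarithmic factors or the running time. It would be useful to achieve three passes with polylogarithmic update time. Two further questions are suggested by the results of \cite{DGL25}.

\begin{question}
How does the two-pass space complexity of approximate weighted minimum cut depend on the accuracy?
\end{question}

\begin{question}
If the weighted edges arrive in random order, do two passes and $\Ot(n)$ bits suffice for an exact minimum cut?
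\end{question}

\section{Crossing Near-Minimum Cuts}\label{sec:structure}

This section proves the combinatorial facts behind both algorithms. We fix an arbitrary spanning tree $T$ on $V$.

\subsection{Partners of a Tree Edge}

Call two distinct tree edges $e,f$ \emph{partners} if $w_G(M(e,f))<4\lambda/3$. For a tree edge $e$, we partially order the other tree edges by writing $f<_e f'$ if $f$ lies on the tree path strictly between $e$ and $f'$.

\begin{lemma}\label{lem:chains}
The partners of $e$ can be partitioned into at most four chains of $<_e$.
\end{lemma}

\begin{proof}
Let $\cov(e)$ be the weight of the edges of $G$ that cover $e$, and let $\cov(e,f)$ be the weight of those that cover both $e$ and $f$. Then
\[
w_G(M(e,f))=\cov(e)+\cov(f)-2\,\cov(e,f).
\]
Both $\cov(e)$ and $\cov(f)$ are cut values, so they are at least $\lambda$. For a partner $f$ we get $2\,\cov(e,f)>\cov(e)-\lambda/3\ge 2\,\cov(e)/3$, that is, $\cov(e,f)>\cov(e)/3$.

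A tree path through $e$ meets each of the two components of $T-e$ in a chain. Suppose that one component contains three pairwise incomparable partners $f_1,f_2,f_3$. An edge that covers $e$ covers at most one of them, so $\cov(e)\ge\sum_i\cov(e,f_i)>\cov(e)$, a contradiction. Thus every antichain of partners has at most four members, and Dilworth's theorem gives the claim.
\end{proof}

\subsection{Finding a Zigzag}

\begin{definition}[Zigzag]
Four ordered pairs $(e_1,f_1),\dots,(e_4,f_4)$ of tree edges form a \emph{zigzag} if all these edges lie on one directed path of $T$ and, in the order of that path,
\[
e_1<e_2<e_3<e_4,\qquad f_1<f_2<f_3<f_4,\qquad e_i<f_i\ \text{ for each } i.
\]
The zigzag is \emph{crossing} if also $e_4<f_1$.
\end{definition}

\begin{lemma}\label{lem:zigzag}
Let $k>0$, and let $\cC$ be a set of ordered pairs of partners that involves at most $N$ tree edges. If $|\cC|>24N+36Nn/k$, then $\cC$ contains a zigzag with $|M(e_1,e_4)|\le k$.
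\end{lemma}

\begin{proof}
We use two kinds of steps between pairs. An \emph{outward step} leads from $(e,f)$ to $(e,f')$, where $f<_e f'$. An \emph{inward step} leads from $(e,f)$ to $(e',f)$, where $e'<_f e$ and $|M(e,e')|\le k/3$. Let $\cD$ be any subset of $\cC$.

At most $4N$ pairs of $\cD$ have no outward step into $\cD$. Indeed, for fixed $e$, each of the four chains of Lemma~\ref{lem:chains} contains the second edge of at most one such pair.

At most $4N(1+3n/k)$ pairs of $\cD$ have no inward step into $\cD$. To see this, fix $f$ and one of its four chains, and list in order the edges $e$ of this chain for which $(e,f)$ is such a pair. Consecutive edges $e'<_f e$ of the list satisfy $|M(e,e')|>k/3$, since otherwise $(e,f)$ would have an inward step to $(e',f)$. These sets $M(e,e')$ are disjoint, so the list has at most $1+3n/k$ members.

Let $\cC_0=\cC$. For $i=0,\dots,5$, let $\cC_{i+1}$ consist of the pairs of $\cC_i$ that have an outward step into $\cC_i$ if $i$ is even, or an inward step into $\cC_i$ if $i$ is odd. At most $24N+36Nn/k$ pairs are lost in total, so $\cC_6$ contains some pair $(e_1,f_1)$. Starting from it, we can take six steps in $\cC$, alternately inward and outward:
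\[
(e_1,f_1)\to(e_2,f_1)\to(e_2,f_2)\to(e_3,f_2)\to(e_3,f_3)\to(e_4,f_3)\to(e_4,f_4).
\]
Direct the tree path from $e_1$ to $f_1$. Each inward step picks an edge of the path strictly between the two current edges. Each outward step prolongs the path beyond its last edge. Hence the pairs $(e_i,f_i)$ form a zigzag. Finally, $M(e_1,e_4)$ is the union of the three sets $M(e_i,e_{i+1})$, each of size at most $k/3$.
\end{proof}

\subsection{The Eight Sectors}

Deleting the eight edges of a crossing zigzag splits $T$ into nine components $U_0,\dots,U_8$, numbered along the path. Thus $e_i$ joins $U_{i-1}$ to $U_i$, and $f_i$ joins $U_{i+3}$ to $U_{i+4}$. Define the \emph{sectors} $V_0=U_0\cup U_8$ and $V_i=U_i$ for $1\le i\le7$, and arrange them on a cycle in this order. Then
\[
M(e_i,f_i)=V_i\cup V_{i+1}\cup V_{i+2}\cup V_{i+3}\qquad(1\le i\le 4).
\]
For an edge $uv$ of $G$, let $d(uv)\in\{0,\dots,4\}$ be the distance on this cycle between the sectors of $u$ and $v$. Call the edge \emph{long} if $d(uv)\ge2$.

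\begin{lemma}\label{lem:sectors}
If each cut $M(e_i,f_i)$ of a crossing zigzag has slack at most $\eta$, then the long edges have total weight at most $4\eta$.
\end{lemma}

\begin{proof}
The four cuts are the four ways of halving the cycle of sectors, so an edge $uv$ crosses exactly $d(uv)$ of them. Therefore
\[
\sum_{uv}d(uv)\,w_G(uv)=\sum_{i=1}^4w_G(M(e_i,f_i))\le4\lambda+4\eta .
\]
Each sector is a nonempty proper subset of $V$, and hence
\[
\sum_{uv:\,d(uv)\ge1}w_G(uv)=\frac12\sum_{i=0}^7w_G(V_i)\ge4\lambda .
\]
Subtracting gives $\sum_{uv:\,d(uv)\ge2}(d(uv)-1)\,w_G(uv)\le4\eta$.
\end{proof}

\section{Exact Minimum Cut in Three Passes}\label{sec:three}

We first describe the last pass, which the two algorithms share. We then prove Theorem~\ref{thm:three}.

\subsection{The Last Pass}\label{sec:last}

Let $\cT$ be the set of trees from Lemma~\ref{lem:trees}. A \emph{candidate} is a tree $T\in\cT$ together with an unordered pair of distinct edges $e,f$ of $T$. Its cut is $S=M(e,f)$.

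\begin{definition}[Estimator]
An \emph{estimator} is a data structure for which every candidate has a \emph{residual graph} $R\le G$, possibly depending on the candidate. Given the candidate, the estimator returns the exact value of $w_G(S)-w_R(S)$ and a number in $[(1-\eps)w_R(S),\,w_R(S)]$. The candidate is \emph{ambiguous} if
\[
w_R(S)>0\qquad\text{and}\qquad w_G(S)\le\lambda+\eps\,w_R(S).
\]
\end{definition}

The \emph{scale} of an ambiguous candidate is the power of two $\rho$ with $\rho\le w_R(S)<2\rho$. There are $O(\log n)$ scales, since the weights are polynomially bounded integers. An ambiguous candidate of scale $\rho$ has slack at most $2\eps\rho$. Its two edges are partners, because $w_R(S)\le w_G(S)$ implies $w_G(S)\le\lambda/(1-\eps)<4\lambda/3$.

\begin{lemma}\label{lem:last}
Suppose that we hold $\cT$, an estimator, and an upper bound $B$ on the number of ambiguous candidates. Then one more pass and $\Ot(B+n)$ more bits suffice to determine $\lambda$ and all minimum cuts.
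\end{lemma}

\begin{proof}
For each candidate, let $L$ be the sum of the two numbers returned. Then
\[
w_G(S)-\eps\,w_R(S)\le L\le w_G(S).
\]
The second number vanishes exactly when $w_R(S)=0$, and in that case $L=w_G(S)$. Among the other candidates, select the $B$ with the smallest $L$, or all of them if there are fewer. During the pass, use one counter to compute the value of each selected cut. Do the same for the $O(n\log n)$ cuts that are crossed by exactly one edge of some tree in $\cT$.

Every candidate with $w_R(S)>0$ and $L\le\lambda$ is ambiguous. There are at most $B$ of these, so all of them are selected. A candidate whose cut is minimum has $L\le\lambda$, so either it is selected or it has $w_R(S)=0$. By Lemma~\ref{lem:trees}, the cuts whose values we now know exactly include all minimum cuts.
\end{proof}

\subsection{Main Algorithm}

Fix $T\in\cT$. The \emph{centroid decomposition} of $T$ removes a vertex that leaves components of at most half the size, and recurses on the components. Let $C_c$ be the component from which the vertex $c$ is removed. Let $E_c$ be the set of edges of $T$ with at least one endpoint in $C_c$. Each vertex lies in $O(\log n)$ of the sets $C_c$, so
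\begin{equation}\label{eq:centroid}
\sum_{c\in V}|E_c|=O(n\log n).
\end{equation}
For distinct tree edges $e,f$, consider the shortest tree path from an endpoint of $e$ to an endpoint of $f$. It may be a single vertex. Let $c=c(e,f)$ be the first vertex of this path to be removed. The whole path lies in $C_c$, so $e,f\in E_c$.

Let $K_c\le G$ consist of the edges of $G$ whose tree path contains the vertex $c$. For $e\in E_c$, let $a_c(e)$ be the weight of the edges of $G$ outside $K_c$ that cover $e$. If $c=c(e,f)$, then every edge that covers both $e$ and $f$ belongs to $K_c$. Hence
\begin{equation}\label{eq:split}
w_G(M(e,f))=a_c(e)+a_c(f)+w_{K_c}(M(e,f)).
\end{equation}
We take $K_{c(e,f)}$ as the residual graph of the candidate $(T,\{e,f\})$.

Let $K'_c$ be obtained from $K_c$ by identifying the two endpoints of every tree edge outside $E_c$ and discarding loops. It has $|E_c|+1$ vertices. Since $e,f\in E_c$, the last term of \eqref{eq:split} is the value of a cut of $K'_c$. Let $K$ be the disjoint union of the graphs $K'_c$ over all $T\in\cT$ and $c\in V$. By \eqref{eq:centroid}, $K$ has $O(n\log^2n)$ vertices. The numbers $a_c(e)$ and one sparsifier of $K$ together form an estimator.

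\begin{algorithm}[ht]
\caption{\textsc{ThreePassMinCut}}\label{alg:three}
\textbf{Pass 1:} Compute a sparsifier of $G$, and from it the trees $\cT$\;
\textbf{Pass 2:} Count $a_c(e)$ for all $T\in\cT$, $c\in V$ and $e\in E_c$, and compute a sparsifier of $K$\;
\textbf{Pass 3:} Apply Lemma~\ref{lem:last} to the estimator given by \eqref{eq:split}, with $B=O(n\log^3n)$\;
\end{algorithm}

\begin{lemma}\label{lem:count3}
For every tree $T\in\cT$, vertex $c$ and scale $\rho$, at most $60|E_c|$ candidates $(T,\{e,f\})$ with $c(e,f)=c$ are ambiguous of scale $\rho$.
\end{lemma}

\begin{proof}
Suppose that there are more, and order each pair arbitrarily. Lemma~\ref{lem:zigzag} with $N=|E_c|$ and $k=n$ gives a zigzag among them. On the path of the zigzag, $c$ lies between $e_i$ and $f_i$ for every $i$. In particular, it comes after $e_4$ and before $f_1$. So the zigzag is crossing, and $c\in V_4$.

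Consider $S=M(e_2,f_2)=V_2\cup V_3\cup V_4\cup V_5$. An edge that crosses $S$ and is not long joins $V_1$ to $V_2$, or $V_5$ to $V_6$. Both $V_1\cup V_2$ and $V_5\cup V_6$ induce subtrees of $T$ that avoid $c$, so such an edge is not in $K_c$. Thus every edge of $K_c$ that crosses $S$ is long. Lemma~\ref{lem:sectors} with $\eta=2\eps\rho$ now gives
\[
\rho\le w_{K_c}(S)\le8\eps\rho<\rho,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Sum the bound of Lemma~\ref{lem:count3} over all vertices, trees and scales. By \eqref{eq:centroid}, there are $O(n\log^3n)$ ambiguous candidates. Lemma~\ref{lem:last} then shows that Algorithm~\ref{alg:three} is correct whenever its two sparsifiers are.

In the second pass, an update to $G$ yields at most one update, with the same increment, to each graph $K'_c$ and each counter $a_c(e)$. These updates can be computed from the trees alone. So $K$ is given by a stream of polynomial length and of the same type as the input, and Lemma~\ref{lem:sparsifier} applies to it. In the turnstile case we use fresh randomness for this pass. No step outside the sparsifiers is randomized.

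\emph{Space and time complexity.} We store $O(\log n)$ trees, $O(n\log^2n)$ counters $a_c(e)$, two sparsifiers on $O(n\log^2n)$ vertices, and $O(n\log^3n)$ selected candidates with their counters. This is $\Ot(n)$ bits. There are $O(n^2\log n)$ candidates to scan, and every step takes polynomial time.
\end{proof}

\section{Exact Minimum Cut in Two Passes}\label{sec:two}

To save a pass, we build an estimator during the first pass. All candidates will share one residual graph, which does not depend on the trees.

\subsection{Spread Residual Graphs}

Let $k$ be a positive integer. Let $\tail_k(v)$ be the total weight of the edges of $G$ at $v$, leaving out the $k$ heaviest.

\begin{definition}[Spread Graph]
A graph $R\le G$ is \emph{$k$-spread} if $w_R(uv)\le\tail_k(v)/k$ for every vertex $v$ and every $u\ne v$.
\end{definition}

We obtain such a graph from standard heavy-hitter summaries. We use the Misra--Gries algorithm \cite{MG82} with the tail analysis of \cite{BICS10}, and bit-testing counters as in \cite{CM05}. We give the details because we must also sparsify the weight that the summaries miss.

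\begin{lemma}\label{lem:spread}
In one pass and $\Ot(nk)$ bits, one can compute, for some $k$-spread graph $R$, a sparsifier of $R$ and a data structure that returns $w_G(uv)-w_R(uv)$ for every pair $uv$. The algorithm is deterministic on insertion-only streams and succeeds with high probability on turnstile streams.
\end{lemma}

\begin{proof}
\emph{Insertion-only streams.} Each vertex keeps positive counters for fewer than $2k$ of its edges. When it receives weight for an edge, it adds that weight to the edge's counter, creating the counter if needed. If it now has $2k$ counters, it subtracts the smallest value $m$ from all of them, deletes the zeros, and \emph{releases} weight $m$ of each of these $2k$ edges.

An update to $uv$ with $u<v$ is given to $u$. Weight of $uv$ released by $u$ is given to $v$. Weight of $uv$ released by $v$ is added to $R$, which is fed to the algorithm of Lemma~\ref{lem:sparsifier}(a). Weight passes only to higher-numbered vertices, so the processing of an update terminates. At the end, $w_G(uv)-w_R(uv)$ is the sum of the counters for $uv$ at $u$ and $v$.

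Let $m_v$ be the sum of the values $m$ subtracted at $v$. The vertex $v$ releases $2km_v$ in total, and at most $m_v$ of any one edge. So it releases at least $km_v$ on edges other than its $k$ heaviest in $G$. It receives at most $w_G(uv)$ of each edge $uv$, and therefore $km_v\le\tail_k(v)$. All weight in $R$ was released by both of its endpoints. Hence $w_R(uv)\le m_v\le\tail_k(v)/k$ for either endpoint $v$.

\emph{Turnstile streams.} Label the vertices by distinct strings of $b=\lceil\log_2n\rceil$ bits. Fix $v$ and give each other vertex $u$ the weight $x_u=w_G(uv)$. Hash these vertices pairwise independently into $8kb$ buckets. For each bucket, bit position and bit value, count the weight of the vertices in that bucket whose label has that value in that position. Define
\[
\hat x_u=(\text{weight in the bucket of }u)-\sum_{i=1}^b(\text{weight in that bucket that differs from $u$ in bit }i).
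\]
Every other vertex in the bucket is added once and subtracted between $1$ and $b$ times. If these vertices have total weight $z$, then $x_u-bz\le\hat x_u\le x_u$.

The probability that $u$ collides with one of the $k$ heaviest neighbors of $v$ is at most $1/8$. The other neighbors contribute at most $\tail_k(v)/(8kb)$ to $z$ in expectation. By Markov's inequality, $bz\le\tail_k(v)/k$ with probability at least $3/4$.

Repeat this $O(\log n)$ times at every vertex. Let $w_F(uv)$ be the maximum of $0$ and all the estimates of $w_G(uv)$ made at $u$ and at $v$. Then $R=G-F$ always satisfies $R\le G$, and it is $k$-spread with high probability. During the pass we also maintain an independent linear sketch of $G$ from Lemma~\ref{lem:sparsifier}(b). After the pass, we subtract $F$ from the sketch one pair at a time and recover a sparsifier of $R$.
\end{proof}

\subsection{Main Algorithm}

The output of Lemma~\ref{lem:spread} is an estimator in which every candidate has residual graph $R$.

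\begin{algorithm}[ht]
\caption{\textsc{TwoPassMinCut}}\label{alg:two}
\textbf{Pass 1:} Compute a sparsifier of $G$, and from it the trees $\cT$. In parallel, run Lemma~\ref{lem:spread} with $k=\lceil\sqrt n\,\rceil$\;
\textbf{Pass 2:} Apply Lemma~\ref{lem:last} to the resulting estimator, with $B=O(n^{3/2}\log^2n)$\;
\end{algorithm}

\begin{lemma}\label{lem:count2}
Let $R$ be $k$-spread. For every tree $T\in\cT$ and scale $\rho$, at most $4nk+24n+36n^2/k$ candidates $(T,\{e,f\})$ are ambiguous of scale $\rho$.
\end{lemma}

\begin{proof}
For each such candidate, the residual weight $w_R(M(e,f))\ge\rho$ is divided between edges to $X(e,f)$ and edges to $Y(e,f)$. Order the pair as $(e,f)$ so that
\begin{equation}\label{eq:heavyend}
w_R\bigl(X(e,f),M(e,f)\bigr)\ge\rho/2 .
\end{equation}
For fixed $e$, the size $|M(e,f)|$ strictly increases along a chain of $<_e$. By Lemma~\ref{lem:chains}, at most $4nk$ of the pairs have $|M(e,f)|\le k$.

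Suppose that more than $24n+36n^2/k$ pairs have $|M(e,f)|>k$. Lemma~\ref{lem:zigzag} gives a zigzag among them with $|M(e_1,e_4)|\le k<|M(e_1,f_1)|$. This forces $e_4<f_1$, so the zigzag is crossing. By Lemma~\ref{lem:sectors}, its long edges have total weight at most $8\eps\rho$ in $G$.

We have $X(e_2,f_2)\subseteq V_0\cup V_1$ and $M(e_2,f_2)=V_2\cup\dots\cup V_5$. An edge between these two sets is long unless it joins $V_1$ to $V_2$. So \eqref{eq:heavyend} gives
\[
\rho/2\le8\eps\rho+w_R(V_1,V_2).
\]
The set $U=V_1\cup V_2\cup V_3=M(e_1,e_4)$ has at most $k$ vertices. Hence $\tail_k(v)\le w_G(\{v\},V\setminus U)$ for every $v\in V_2$. Since $R$ is $k$-spread,
\[
w_R(V_1,V_2)\le\sum_{v\in V_2}\frac{|V_1|}{k}\,\tail_k(v)\le w_G(V_2,V\setminus U)\le8\eps\rho .
\]
The last step holds because every edge from $V_2$ to $V\setminus U$ is long. We conclude that $\rho/2\le16\eps\rho$, which is false for $\eps=1/50$.
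\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Take $k=\lceil\sqrt n\,\rceil$ and sum the bound of Lemma~\ref{lem:count2} over all trees and scales. There are $O(n^{3/2}\log^2n)$ ambiguous candidates, so Algorithm~\ref{alg:two} is correct by Lemmas~\ref{lem:last} and~\ref{lem:spread}.

\emph{Space and time complexity.} The estimator takes $\Ot(nk)$ bits and the second pass takes $\Ot(B+n)$ more. Both are $\Ot(n^{3/2})$. Every step takes polynomial time.
\end{proof}

\section{Two-Pass Lower Bound}\label{sec:lower}

We prove Theorem~\ref{thm:lower} by a reduction from a three-player communication game. In this section $k\ge2$ is an integer, and the graph will have $O(k^2)$ vertices. Information is measured in nats, and $\TV$ denotes total variation distance.

\subsection{Hiding an Index}

\begin{definition}[Hidden Index]
A \emph{planted $(K,m)$-instance} is a tuple $(x,c,y,g)$ drawn as follows. The table $x\in\Z_3^{K\times m}$, the pointer $c\in[K]$ and the index $g\in[m]$ are uniform and independent. The string $y\in\Z_3^m$ is given by $y_i=x[c,i]+\xi_i$, where $\xi_g=0$ and the other $\xi_i$ are independent and uniform in $\{1,2\}$. A \emph{null} instance is drawn in the same way, except that $\xi_g$ is also uniform in $\{1,2\}$.
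\end{definition}

In a planted instance, $g$ is the only position where $y$ agrees with row $c$ of $x$. In a null instance, $g$ is independent of $(x,c,y)$. The next lemma says that a short summary of $x$ does not help the holder of $(c,y)$ to find $g$. Its proof follows the information-theoretic analysis of set disjointness in \cite{BJKS04}.

\begin{lemma}\label{lem:hide}
Let $\pi=\pi(x)$ be a function of $x$ with values in $\{0,1\}^\mu$. The distributions of $(\pi,c,y,g)$ for planted and for null instances are within total variation distance $\sqrt{2\mu/(Km)}$.
\end{lemma}

\begin{proof}
In both cases $(c,y,g)$ is uniform. Conditioned on it, the entries of $x$ are independent, and only the distribution of $x[c,g]$ differs between the two cases. Let $P_a$ be the conditional distribution of $\pi$ when this entry is set to $a\in\Z_3$. It depends on $c$, $g$ and $(y_i)_{i\ne g}$, but not on $y_g$.

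The conditional distribution of $\pi$ is $P_{y_g}$ in the planted case and $\frac12(P_{y_g+1}+P_{y_g+2})$ in the null case. By convexity, and since $y_g$ is uniform, the distance in the lemma is at most
\[
\tfrac12\,\E\bigl[\TV(P_{y_g},P_{y_g+1})+\TV(P_{y_g},P_{y_g+2})\bigr]=\E\bigl[\TV(P_{y_g+1},P_{y_g+2})\bigr]=:\tau .
\]
From now on we work with null instances. Each of $P_{y_g+1}$ and $P_{y_g+2}$ is at distance $\frac12\TV(P_{y_g+1},P_{y_g+2})$ from their average. Pinsker's and Jensen's inequalities therefore give $\tau^2/2\le I(\pi;x[c,g]\mid c,y,g)$. Moreover,
\begin{align*}
I(\pi;x[c,g]\mid c,y,g)
&=\frac1{Km}\sum_{d=1}^K\sum_{i=1}^m I(\pi;x[d,i]\mid y,\,c=d)\\
&\le\frac1{Km}\sum_{d=1}^K I(\pi;x[d,\cdot]\mid y,\,c=d)
\le\frac1{Km}\sum_{d=1}^K I(\pi;x[d,\cdot])\le\frac{\mu}{Km}.
\end{align*}
The first inequality holds because the entries of row $d$ are independent given $y$ and $c=d$. The second holds because, given $c=d$ and row $d$, the string $y$ is independent of $\pi$. The third holds because the rows are independent and $H(\pi)\le\mu$.
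\end{proof}

\paragraph{The Game.}
Independently draw a uniform matrix $Z\in\{0,1\}^{k\times k^2}$, a planted $(k^2,k)$-instance $(x,c,y,g)$, and a planted $(k,k^2)$-instance $(x',c',y',h)$. Alice receives $Z$, Bob receives $(x,x')$, and Carol receives $(c,y,c',y')$. Four public messages of $\mu$ bits each are sent, by Alice, Bob, Carol and Alice in this order. Bob and Carol then pool their inputs and must output $Z[g,h]$.

\begin{lemma}\label{lem:game}
Every protocol for this game that succeeds with probability at least $2/3$ has $\mu\ge k^3/648$.
\end{lemma}

\begin{proof}
By averaging, we may assume that the protocol is deterministic. Let $\Pi$ be the sequence of four messages, let $\pi$ be Bob's message, and put $\delta=\sqrt{2\mu/k^3}$.

We first show that $\Pi$ says little about $(g,h)$. The triple $(\Pi,g,h)$ is a function of $(Z,\pi,c,y,g,c',y',h)$. If we fix $Z$ and one of the two instances, then $\pi$ is a function of the table of the other instance. So, by Lemma~\ref{lem:hide}, replacing the two planted instances by null instances, one at a time, changes the distribution of $(\Pi,g,h)$ by at most $2\delta$. After both replacements, $(g,h)$ is uniform and independent of $\Pi$. The distribution of $\Pi$ alone also changes by at most $2\delta$. Hence, in the real game, $(\Pi,g,h)$ is within distance $4\delta$ of $(\Pi,\bar g,\bar h)$, where $(\bar g,\bar h)$ is uniform and independent of $\Pi$.

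Next, let $\beta_{i,j}(\Pi)=\bigl|\Pr[Z[i,j]=1\mid\Pi]-\frac12\bigr|\in[0,\frac12]$. By Pinsker's inequality and the independence of the entries of $Z$,
\[
\sum_{i,j}2\,\E[\beta_{i,j}(\Pi)^2]\le\sum_{i,j}I(Z[i,j];\Pi)\le H(\Pi)\le4\mu .
\]
Therefore $\E[\beta_{\bar g,\bar h}(\Pi)]\le\delta$, and so $\E[\beta_{g,h}(\Pi)]\le\delta+\frac12\cdot4\delta=3\delta$.

Finally, $Z$ is independent of the pooled input of Bob and Carol, and that input determines $(g,h)$. By the rectangle property of protocols, this independence persists after conditioning on $\Pi$. The success probability is thus at most $\frac12+\E[\beta_{g,h}(\Pi)]\le\frac12+3\delta$. It follows that $\delta\ge1/18$.
\end{proof}

\subsection{Reduction to Minimum Cut}

\paragraph{Construction of $G$.}
Let $\ell=3k^2$, and identify each $j\in[\ell]$ with a pair $(h_j,a_j)\in[k^2]\times\Z_3$. Set
\[
A=2(k+1)(\ell+1),\qquad W=4A\ell^2 .
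\]
The graph is built around a cycle formed by two paths $u_0,\dots,u_k$ and $v_0,\dots,v_\ell$ with common ends $s=u_0=v_0$ and $t=u_k=v_\ell$. To \emph{glue} two vertices means to join them by an edge of weight $4kW$. Every vertex outside the cycle will be glued to exactly one cycle vertex.

We will exhibit a cut of value less than $4kW$, so no minimum cut separates glued vertices. We therefore compute all cut values with glued vertices identified. Loops and edges of weight zero are omitted. For $i\in[k]$ and $j\in[\ell]$, let
\[
S_{i,j}=\{u_0,\dots,u_{i-1}\}\cup\{v_0,\dots,v_{j-1}\}.
\]
There are three groups of edges.

\emph{Group 1: the matrix.} Let $D[i,j]=Z[i,h_j]$ for $(i,j)\in[k]\times[\ell]$, and $D[i,j]=0$ for all other indices. For $0\le p\le k$ and $0\le q\le\ell$, Alice inserts the edge $u_pv_q$ with weight $2-\Delta_{p,q}\ge0$, where
\[
\Delta_{p,q}=D[p+1,q+1]-D[p+1,q]-D[p,q+1]+D[p,q].
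\]
By telescoping, all row and column sums of $\Delta$ vanish, and $\sum_{p<i,\,q<j}\Delta_{p,q}=D[i,j]$. Hence $\Delta$ sums to $-D[i,j]$ over each of the ranges $\{p<i,\,q\ge j\}$ and $\{p\ge i,\,q<j\}$. These two ranges index the edges that cross $S_{i,j}$. So this group has total weight at most $A$, and its contribution to $S_{i,j}$ is
\begin{equation}\label{eq:matrix}
2i(\ell+1-j)+2(k+1-i)j+2Z[i,h_j].
\end{equation}

\emph{Group 2: selecting the column.} For $d\in[k]$ and $j\in[\ell]$, define the indicators
\[
\phi_d(j)=\mathbf 1\bigl[a_j\ne x'[d,h_j]\bigr],\qquad\psi(j)=\mathbf 1\bigl[a_j\ne y'_{h_j}\bigr],
\]
and put $\phi_d(0)=\phi_d(\ell+1)=0$. Add vertices $z_1,\dots,z_k$. For $d\in[k]$ and $0\le q\le\ell$, Bob inserts the edges $z_dv_q$ and $tv_q$, each with weight $A(1+\phi_d(q+1)-\phi_d(q))\ge0$. Carol glues $z_{c'}$ to $t$ and every other $z_d$ to $s$. For each $j\in[\ell]$, she also inserts $v_{j-1}v_j$ with weight $2A(\ell-j+\psi(j))$.

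For $d\ne c'$, exactly one of Bob's two edges at $v_q$ crosses $S_{i,j}$. Summing over $q$ gives $A(\ell+1)$. For $d=c'$, both edges cross if $q<j$ and neither crosses otherwise, which gives $2A(j+\phi_{c'}(j))$. Including Carol's edge, the contribution of this group to $S_{i,j}$ is
\begin{equation}\label{eq:column}
(k-1)A(\ell+1)+2A\ell+2A\bigl(\phi_{c'}(j)+\psi(j)\bigr).
\end{equation}
The last term vanishes only if $x'[c',h_j]=a_j=y'_{h_j}$. This happens exactly for the index $j^*$ that corresponds to $(h,y'_h)$. Excluding glue, Groups~1 and~2 have total weight at most $A+2kA(\ell+1)+2A\ell^2<W$.

\emph{Group 3: selecting the row.} As in \cite{Zel11}, we test for an edge by cutting off its two endpoints, whose degrees are known. Identify $[k^2]$ with $[k]\times[k]$, and write $c=(c_1,c_2)$. For each $i\in[k]$, add a copy $P_i$ of $[k]$ and a copy $Q_i$ of $[k]\times\Z_3$ to the vertex set.

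Bob joins $d_1\in P_i$ to $(d_2,a)\in Q_i$ by an edge of weight $W$ if $x[(d_1,d_2),i]=a$. Each vertex receives at most $k$ such edges. He then joins each vertex of $P_i\cup Q_i$ to $u_i$ by an edge that brings its weighted degree to exactly $kW$. Carol glues $c_1\in P_i$ and $(c_2,y_i)\in Q_i$ to $u_{i-1}$, and glues the rest of $P_i\cup Q_i$ to $u_i$. After identification, Bob's edges amount to a single edge $u_{i-1}u_i$ of weight
\[
2kW-2W\cdot\mathbf 1\bigl[x[c,i]=y_i\bigr]=
\begin{cases}(2k-2)W&\text{if } i=g,\\ 2kW&\text{otherwise.}\end{cases}
\]
Finally, Carol inserts each edge $v_{j-1}v_j$ with weight $(2k-1)W$.

\begin{lemma}\label{lem:graph}
The unique minimum cut of $G$ is $S_{g,j^*}$. Its value is $2Z[g,h]$ plus a number that depends only on $k$, $g$ and $j^*$.
\end{lemma}

\begin{proof}
After identification, Group~3 forms a cycle through all vertices, and every cut contains at least two edges of this cycle. The edge $u_{g-1}u_g$ and any one edge $v_{j-1}v_j$ have total weight $(4k-3)W$. Every other set of two or more cycle edges has weight at least $(4k-2)W$.

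Groups~1 and~2 add less than $W$ to any cut. So each cut $S_{g,j}$ has value less than $(4k-2)W$. This justifies the identification of glued vertices, and it shows that every minimum cut has the form $S_{g,j}$.

For $j\ne j^*$, the quantity \eqref{eq:column} exceeds its value at $j^*$ by at least $2A$, whereas \eqref{eq:matrix} always lies in $[0,A]$. Hence the minimum is attained only at $j^*$. Its value is the sum of $(4k-3)W$, \eqref{eq:matrix} and \eqref{eq:column}, and $h_{j^*}=h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
The graph has $7k^2+2k$ vertices and integer weights of size $O(kW)=O(k^8)$. Each player's edges depend only on that player's input. Let the stream list Alice's edges, then Bob's, and then Carol's.

Given a two-pass algorithm with $\mu$ bits of memory, the players run it and send its memory state as their messages. The four messages take it through the first pass and through Alice's part of the second. Bob and Carol then finish the second pass. Together they know $g$ and $j^*$, so by Lemma~\ref{lem:graph} the minimum cut value tells them $Z[g,h]$. Lemma~\ref{lem:game} gives $\mu=\Omega(k^3)$.

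If the algorithm outputs only a partition, the players build two copies of $G$ that share the vertex $s$. The second copy uses the complement of $Z$ and is otherwise the same. The value of a cut is the sum of its values in the two copies, so the minimum cut splits only the copy whose own minimum cut is smaller. This is the first copy if and only if $Z[g,h]=0$. Again $\mu=\Omega(k^3)$.

To list each edge only once, give each player a private copy of every vertex, and let Alice glue the three copies together. Each player inserts edges on his or her own copies, after merging parallel ones. This triples the number of vertices and does not change the graph obtained by identification. Finally, for a given large $n$, choose $k=\Theta(\sqrt n)$ so that the graph has at most $n$ vertices, and glue the spare vertices to $s$. The weights are $O(n^4)$, and $\mu=\Omega(n^{3/2})$.
\end{proof}

\begin{thebibliography}{LNSW26}

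\bibitem[ACK19]{ACK19}
S.~Assadi, Y.~Chen, and S.~Khanna.
Polynomial pass lower bounds for graph streaming algorithms.
In \emph{STOC}, 2019.

\bibitem[AD21]{AD21}
S.~Assadi and A.~Dudeja.
A simple semi-streaming algorithm for global minimum cuts.
In \emph{SOSA}, 2021.

\bibitem[Ben95]{Ben95}
A.~A. Bencz\'ur.
A representation of cuts within $6/5$ times the edge connectivity with applications.
In \emph{FOCS}, 1995.

\bibitem[BICS10]{BICS10}
R.~Berinde, P.~Indyk, G.~Cormode, and M.~J. Strauss.
Space-optimal heavy hitters with strong error bounds.
\emph{ACM Trans. Database Syst.}, 35(4), 2010.

\bibitem[BJKS04]{BJKS04}
Z.~Bar-Yossef, T.~S. Jayram, R.~Kumar, and D.~Sivakumar.
An information statistics approach to data stream and communication complexity.
\emph{J. Comput. Syst. Sci.}, 68(4), 2004.

\bibitem[BSS12]{BSS12}
J.~Batson, D.~A. Spielman, and N.~Srivastava.
Twice-Ramanujan sparsifiers.
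\emph{SIAM J. Comput.}, 41(6), 2012.

\bibitem[CKL22]{CKL22}
Y.~Chen, S.~Khanna, and H.~Li.
On weighted graph sparsification by linear sketching.
In \emph{FOCS}, 2022.

\bibitem[CM05]{CM05}
G.~Cormode and S.~Muthukrishnan.
What's hot and what's not: tracking most frequent items dynamically.
\emph{ACM Trans. Database Syst.}, 30(1), 2005.

\bibitem[CP92]{CP92}
V.~Capoyleas and J.~Pach.
A Tur\'an-type theorem on chords of a convex polygon.
\emph{J. Combin. Theory Ser. B}, 56(1), 1992.

\bibitem[DGL$^+$25]{DGL25}
M.~Ding, A.~Garces, J.~Li, H.~Lin, J.~Nelson, V.~Shah, and D.~P. Woodruff.
Space complexity of minimum cut problems in single-pass streams.
In \emph{ITCS}, 2025. arXiv:2412.01143.

\bibitem[DKL76]{DKL76}
E.~A. Dinitz, A.~V. Karzanov, and M.~V. Lomonosov.
On the structure of a family of minimal weighted cuts in a graph.
In \emph{Studies in Discrete Optimization}, Nauka, 1976.

\bibitem[FJK$^+$20]{FJK20}
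Z.~F\"uredi, T.~Jiang, A.~Kostochka, D.~Mubayi, and J.~Verstra\"ete.
Tight paths in convex geometric hypergraphs.
\emph{Advances in Combinatorics}, 2020.

\bibitem[GZ22]{GZ22}
M.~Ghaffari and G.~Zuzic.
Universally-optimal distributed exact min-cut.
In \emph{PODC}, 2022.

\bibitem[HRR98]{HRR98}
M.~R. Henzinger, P.~Raghavan, and S.~Rajagopalan.
Computing on data streams.
In \emph{External Memory Algorithms}, DIMACS Series, volume~50, 1998.

\bibitem[Kar00]{Kar00}
D.~R. Karger.
Minimum cuts in near-linear time.
\emph{J. ACM}, 47(1), 2000.

\bibitem[KK25]{KK25}
Y.~Kenneth-Mordoch and R.~Krauthgamer.
Cut-query algorithms with few rounds.
arXiv:2506.20412, 2025.

\bibitem[LMW26]{LMW26}
H.~Lin, V.~Mirrokni, and D.~P. Woodruff.
Near-optimal space and time cut sparsification in turnstile streams.
arXiv:2611.03604, 2026.

\bibitem[LNSW26]{LNSW26}
Y.~P. Liu, H.-A. Nguyen, V.~Shah, and D.~P. Woodruff.
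A nearly optimal min-cut algorithm for dynamic streams.
arXiv:2610.34097, 2026.

\bibitem[McG14]{McG14}
A.~McGregor.
Graph stream algorithms: a survey.
\emph{SIGMOD Record}, 43(1), 2014.

\bibitem[MG82]{MG82}
J.~Misra and D.~Gries.
Finding repeated elements.
\emph{Sci. Comput. Program.}, 2(2), 1982.

\bibitem[MN20]{MN20}
S.~Mukhopadhyay and D.~Nanongkai.
Weighted min-cut: sequential, cut-query, and streaming algorithms.
In \emph{STOC}, 2020.

\bibitem[NW61]{NW61}
C.~St.~J.~A. Nash-Williams.
Edge-disjoint spanning trees of finite graphs.
\emph{J. London Math. Soc.}, 36, 1961.

\bibitem[RSW18]{RSW18}
A.~Rubinstein, T.~Schramm, and S.~M. Weinberg.
Computing exact minimum cuts without knowing the graph.
In \emph{ITCS}, 2018.

\bibitem[Zel11]{Zel11}
M.~Zelke.
Intractability of min- and max-cut in streaming graphs.
\emph{Inf. Process. Lett.}, 111(3), 2011.

\end{thebibliography}

\end{document}
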